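\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathrm f}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
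\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title{Galois invariance of central zeros via constant terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Clozel, Kret and Ta\"ibi proved that the vanishing at $1/2$ of certain standard
and Rankin $L$-functions over an arbitrary number field is invariant under
$\Aut(\C)$. We give a short proof, based on the restriction of ordinary
cohomology to two opposite parabolic subgroups. For regular representations the
argument takes place on a general linear group, and needs neither self-duality,
nor superregularity, nor the endoscopic classification. The one remaining case,
in which the weight $0$ is repeated, follows from the same argument on an even
orthogonal group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A motive with coefficients in a number field has one $L$-function for each
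complex embedding of that field. Deligne's conjecture \cite{De} predicts that, at
a critical integer, these functions vanish all together or not at all. On the
automorphic side, a change of embedding corresponds to the action of $\Aut(\C)$
on algebraic cuspidal representations, which we first recall.

Let $F$ be a number field and $\A$ its ring of ad\`eles. The infinitesimal
character of a cuspidal representation $\pi$ of $\GL_r(\A)$ consists of $r$
\emph{weights} $p_{\iota,i}$ for each embedding $\iota\colon F\to\C$. One calls
$\pi$ \emph{regular} if they are distinct for each $\iota$, \emph{algebraic} if
they lie in $\frac{r-1}2+\Z$, and \emph{half-algebraic} if $\pi[1/2]$ is
algebraic, where $\pi[s]=\pi\otimes|\det|^s$. An algebraic $\pi$ is essentially
tempered at infinity. If it is also regular, then for $a\in\Aut(\C)$ there is a
cuspidal representation $a(\pi)$ with finite part $\pi_\ff\otimes_{\C,a}\C$ and
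weights $p_{a^{-1}\iota,i}$ \cite[Lemme 4.9, Th\'eor\`eme 3.13]{Cl}. We put
$\tilde a(\pi)=a(\pi[x])[-x]$ for any $x\in\frac12\Z$ such that $\pi[x]$ is
algebraic. This operation preserves unitarity, which amounts to the vanishing of
the sum of all the weights. The weights of a second representation $\rho$, of
$\GL_t(\A)$, are written $q_{\iota,j}$.

Clozel, Kret and Ta\"ibi \cite{CKT}, extending \cite{CK}, proved that the
vanishing of the central Rankin value is preserved by $\tilde a$ for self-dual or
conjugate self-dual pairs of opposite types, under conditions of superregularity
and disjointness on the weights. They attach to a non-zero central value a
residual representation of a classical group, and conjugate it by means of the
rational structure on weighted cohomology. For special base fields there is an
older approach, which goes back to Harder \cite{Ha}. Harder and Raghuram
\cite{HR} for $F$ totally real, and Raghuram \cite{Ra} for $F$ totally imaginary,
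use the Eisenstein cohomology of $\GL_{r+t}$ to prove the rationality of ratios of
successive critical values. Both \cite{Ra} and \cite{CK} attribute the invariance
of vanishing over totally imaginary fields to M{\oe}glin.

We prove the following two statements, for any $F$ and any $a\in\Aut(\C)$.

\begin{thmx}\label{thm:A}
Let $\pi$ and $\rho$ be regular unitary cuspidal representations of $\GL_r(\A)$
and $\GL_t(\A)$, each algebraic or half-algebraic. Suppose that all the numbers
$p_{\iota,i}+\frac12-q_{\iota,j}$ are non-zero integers. Then
\[ L(1/2,\pi\times\rho^\vee)=0\iff
   L(1/2,\tilde a(\pi)\times\tilde a(\rho)^\vee)=0. \]
\end{thmx}

Recall that a self-dual $\pi$ is \emph{symplectic} if $L(s,\pi,\wedge^2)$ has a
pole at $s=1$, and \emph{orthogonal} otherwise. The pole, if any, is simple.

\begin{thmx}\label{thm:B}
Let $r$ and $t$ be even, let $\pi$ be cuspidal, algebraic and symplectic, and let
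$\rho$ be cuspidal, half-algebraic and orthogonal. Suppose that for each $\iota$
the $2r+t$ integers $p_{\iota,i}\pm\frac12$, $q_{\iota,j}$ are distinct, except
that $0$ may occur twice. Let $\rho'=\tilde a(\rho)$ be the cuspidal
representation whose Satake parameters are, at almost all places, the images
under $a$ of those of $\rho$ \textup{(}see Remark~\ref{rem:exist}\textup{)}. Then
\[ L(1/2,\pi\times\rho)=0\iff L(1/2,a(\pi)\times\rho')=0. \]
\end{thmx}

Together these contain the four vanishing theorems of \cite{CKT}. In each of
those, the differences $p_{\iota,i}-q_{\iota,j}$ lie in $\frac12+\Z$, and
disjointness and superregularity exclude the values $\pm\frac12$. So
Theorem~\ref{thm:A} gives their Theorem 4.1 (take $\rho=1$) and their Theorem 5.1.
Applied over the quadratic extension, it gives the conjugate self-dual theorem of
their \S11, whose $L$-function is that of $\mathrm{std}\otimes\mathrm{std}^\vee$.
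In their Theorem 10.1, the general self-dual statement, $\pi$ is always regular.
If $\rho$ is regular too, Theorem~\ref{thm:A} applies, and otherwise
Theorem~\ref{thm:B} does.

\medskip

The two theorems have the same proof. Take $G=\GL_{r+t}$ or $\SO_{2r+t}$, and a
parabolic subgroup $P$ with Levi factor $\GL_r\times\GL_t$ or
$\GL_r\times\SO_t$. The parts of the constant terms along $P$ and $\bar P$ which
belong to $(\pi[1/2],\rho)$ define two maps $r^+$ and $r^-$ on the cohomology of
$G$. Let $T$ be the intertwining operator from $P$ to $\bar P$. There are four
steps.
\begin{enumerate}
\item The order of $T$ at $1/2$ is that of the Rankin $L$-function in the linear
case, and one less in the orthogonal case.
\item If $T$ is holomorphic, then $r^-$ factors through $r^+$. If $T$ vanishes,
then $r^-=0$.
\item If the central value is not zero, the leading coefficient of the Eisenstein
series gives a class $x$ with $r^-x\ne0$, and with $r^+x=0$ in the orthogonal
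case.
\item So the central value is non-zero exactly when $r^-\ne0$ (linear case), or
$\ker r^+\not\subset\ker r^-$ (orthogonal case). These conditions are
topological, hence invariant under $\Aut(\C)$.
\end{enumerate}

Like \cite{CKT}, we rely on Franke's general theorems on automorphic forms. We do
not need weighted cohomology or the theorem of Nair and Rai, the classification
of unitary cohomological representations, or any symplectic, odd orthogonal or
unitary group. The use of $\GL_{r+t}$ comes from \cite{Ha,HR,Ra}. As we only ask
whether a map is zero, we can do without the Manin--Drinfeld splitting of the
boundary cohomology, the combinatorial lemma and the archimedean computations of
\cite{HR,Ra}, and the nature of $F$ plays no role. The orthogonal Eisenstein
series, and the idea of restricting its residue to the boundary in the lowest
degree, come from \cite{CK,CKT}. That restriction is controlled by a theorem of
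Rohlfs and Speh, which we prove in \S\ref{sec:arch} by counting roots. Step (1)
is a known calculation, included as an appendix.

\medskip
\noindent\textbf{Remark.} The invariance of root numbers in \cite[\S12]{CKT} is a
separate local computation, and we do not revisit it.

\medskip
\noindent\textbf{Caveat.} Theorem~\ref{thm:A} is unconditional.
Theorem~\ref{thm:B} uses Arthur's classification \cite{Ar} for even orthogonal
groups of degree at most $t$. It is therefore subject to the same proviso, on the
twisted weighted fundamental lemma, as the results of \cite{CKT}.

\section{Cohomology of induced representations}\label{sec:arch}

In this section $G$ is the group of real points of a connected reductive group,
$K$ is a maximal compact subgroup with Cartan involution $\theta$, and $V$ is an
irreducible algebraic representation of $G_\C$. For a $(\fg,K)$-module $X$ we put
\[ H^n(X)=H^n(\fg,K^0;X\otimes V). \]
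We write $\ind$ for normalized and $\Ind$ for unnormalized induction. Let $Q=LU$
be a parabolic subgroup, with $L$ stable under $\theta$. Shapiro's lemma and
Kostant's theorem \cite[III.2--3]{BW} give, naturally in the
$(\fl,K\cap L)$-module $Y$,
\begin{equation}\label{eq:shapiro}
H^n(\ind_QY)=\bigoplus_jH^{n-j}(\fl,K^0\cap L;Y\otimes W^j),\qquad
W^j=\delta_Q^{1/2}\otimes H^j(\fu,V).
\end{equation}
Each infinitesimal character $\Lambda$ of $L$ which induces that of $V^\vee$ is
dual to that of exactly one irreducible constituent of $W^\bullet$. This
constituent lies in degree
\begin{equation}\label{eq:kostant}
j=\#\{\text{roots $\alpha$ in $\fu$}:\langle\Lambda,\alpha\rangle>0\}.
\end{equation}
We also recall from \cite[II.5, III.5]{BW} that an irreducible essentially
tempered $X$ with the infinitesimal character of $V^\vee$ has $H^\bullet(X)\ne0$,
and that a discrete series has cohomology only in degree $\frac12\dim G/K$.

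\begin{lemma}\label{lem:nonzero}
Let $Y$ be irreducible and essentially tempered, and suppose that $\ind_QY$ has
the infinitesimal character of $V^\vee$. Suppose that each character of
$\pi_0(K^0\cap L)$ extends to a character $\varepsilon$ of $\pi_0(L)$ with
$Y\otimes\varepsilon\simeq Y$. Then $H^\bullet(\ind_QY)\ne0$.
\end{lemma}

\begin{proof}
The space $H^\bullet(\fl,(K\cap L)^0;Y\otimes W^\bullet)$ is non-zero by what was
just recalled. The finite abelian group $\pi_0(K^0\cap L)$ acts on it, and the
set of characters which occur is stable under all twists. So the trivial
character occurs, and \eqref{eq:shapiro} applies.
\end{proof}

For unitary $J$, the next statement is essentially the theorem of Rohlfs and Speh
\cite{RS}, which is extended to all coefficients in \cite[\S9]{CKT} by
cohomological induction. See also \cite{Mu} for parabolic subgroups which are
maximal over $\R$. We need no unitarity.

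\begin{theorem}\label{thm:RS}
Let $Y$ be irreducible and essentially tempered, with exponent strictly negative
for $Q$. Let $J$ be the Langlands submodule of $I=\ind_QY$. If $H^\bullet(I)\ne0$
and $q$ is its lowest degree, then $H^q(J)\to H^q(I)$ is bijective.
\end{theorem}

\begin{proof}
Let $J$ be any irreducible module with the infinitesimal character of $V^\vee$.
As this character is regular, $J$ is the unique irreducible submodule of a
standard module $I=\ind_Q(\delta\otimes e^\nu)$, where now $Q=L^1AU$ is a
Langlands decomposition, $\delta$ is a discrete series of $L^1$, and
$\langle\nu,\alpha\rangle\le0$ for the roots $\alpha$ in $\fu$. By induction in
stages, the pair $J\subset I$ of the statement is of this kind.

Take roots with respect to the sum of $\operatorname{Lie}A$ and a compact Cartan
subalgebra of $L^1$. Let $\Lambda$ be the sum of $\nu$ and the Harish-Chandra
parameter of $\delta$, and call $\alpha$ positive if
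$\langle\Lambda,\alpha\rangle>0$. Put $\bar\alpha=-\theta\alpha$ and
\[ m=\#\{\alpha:\alpha<0,\ \bar\alpha<0\},\qquad
   \ell(J)=\tfrac12(m+\dim A). \]
Up to an additive constant, $\ell(J)$ is the usual length of $J$, that is, the
dimension of the corresponding $K_\C$-orbit on the flag variety. We use its basic
property: every composition factor of $I/J$ has length smaller than $\ell(J)$
\cite[Definition 8.1.4 and \S8.6]{Vo}.

The involution $\alpha\mapsto\bar\alpha$ permutes the roots in $\fu$, and
$\langle\Lambda,\alpha+\bar\alpha\rangle=2\langle\nu,\alpha\rangle$. Hence the
roots counted by $m$ lie in $\fu$, and the other roots in $\fu$ come in pairs
$\{\alpha,\bar\alpha\}$ of opposite signs. So $\dim U=2j+m$, with $j$ as in
\eqref{eq:kostant}. Put $d=\dim G/K$ and $d_1=\dim L^1/(K\cap L^1)$, so that
$d=d_1+\dim A+\dim U$. By \eqref{eq:shapiro} and the K\"unneth formula,
$H^\bullet(I)$ either is zero or begins exactly in degree
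\[ q(J):=j+d_1/2=d/2-\ell(J). \]

We show by induction on $\ell(J)$ that $H^n(J)\to H^n(I)$ is bijective for
$n\le q(J)$; in particular $H^n(J)=0$ for $n<q(J)$. Each composition factor $J'$
of $I/J$ has $q(J')>q(J)$. Therefore $H^n(I/J)=0$ for $n\le q(J)$, and the long
exact sequence finishes the proof.
\end{proof}

\section{Constant terms and the action of $\Aut(\C)$}\label{sec:ct}

Now let $G$ be a connected reductive group over $F$. We use the notation of
\S\ref{sec:arch} for $G(F_\infty)$. Let $P^+=P=MN$ be a maximal parabolic
subgroup and $P^-=\bar P=M\bar N$ its opposite. Put
$\fa_M=\operatorname{Hom}(X^*(M)_F,\R)$, and regard functions on $\fa_M$ as
functions on $M(\A)$ in the usual way. We write $\cA(G)$ and $\cA(M)$ for the
spaces of all automorphic forms, with no condition on the action of the centre.

Let $\tau$ be a cuspidal representation of $M(\A)$, not necessarily unitary. Let
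$\cA(M)_\tau$ consist of the generalized eigenvectors, with the eigenvalues of
$\tau$, for the spherical Hecke algebra outside some finite set of places. It is
a canonical direct summand of $\cA(M)$. We call $\tau$ \emph{isolated} if
$\cA(M)_\tau$ consists of cusp forms. By the decomposition according to cuspidal
support \cite[III.2.6]{MW2}, this holds if no representation induced from a
cuspidal representation of a proper Levi subgroup of $M$ has the Satake
parameters of $\tau$ at almost all places. For isolated $\tau$ we have
\[ \cA(M)_\tau=\cC_\tau\otimes\C[\fa_M], \]
where $\cC_\tau$ is the sum of the cuspidal representations nearly equivalent to
$\tau$, and $\C[\fa_M]$ is the ring of polynomial functions.

Taking the constant term along $P^\pm$ and projecting onto this summand, we
obtain
\[ c^\pm\colon\cA(G)\to\cA^\pm:=\ind_{P^\pm}\cA(M)_\tau,\qquad
   r^\pm\colon H^\bullet(\cA(G))\to H^\bullet(\cA^\pm). \]

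\begin{lemma}\label{lem:poly}
For any cuspidal $\tau$, the map
$H^\bullet(\ind_{P^\pm}\tau)\to H^\bullet(\ind_{P^\pm}(\tau\otimes\C[\fa_M]))$ is
surjective. It is bijective in the lowest degree in which its source is non-zero.
\end{lemma}

\begin{proof}
Apply \eqref{eq:shapiro}, and split off the central factor $\fa_M$ of
$M(F_\infty)$ by the K\"unneth formula. Only the part of $\tau\otimes W^\bullet$
on which $\fa_M$ acts trivially contributes. We have
$H^\bullet(\fa_M,\C)=\bigwedge^\bullet\fa_{M,\C}^*$, while
$H^\bullet(\fa_M,\C[\fa_M])=\C$ by the Poincar\'e lemma. So the map is the
augmentation $B\otimes\bigwedge^\bullet\fa_{M,\C}^*\to B$, for some graded space
$B$.
\end{proof}

For $R\in\{G,P,\bar P\}$, let $H^\bullet(X_R,V)$ be the direct limit over $K_\ff$
of the cohomology of $R(F)\backslash G(\A)/K^0K_\ff$, with coefficients in the
local system defined by $V$. Franke's theorem \cite[Theorem 18]{Fr} states that
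\begin{equation}\label{eq:franke}
H^\bullet(X_G,V)=H^\bullet(\cA(G))\quad\text{as $G(\A_\ff)$-modules.}
\end{equation}
(Franke divides by the split centre. By the Poincar\'e lemma this changes neither
side.) Averaging over the unipotent radical is an isomorphism on de Rham
cohomology, by van Est's theorem. So \eqref{eq:shapiro} and Franke's theorem for
$M$ give
\[ H^\bullet(X_{P^\pm},V)=H^\bullet(\Ind_{P^\pm}\cA(M)), \]
and pull-back from $X_G$ to $X_{P^\pm}$ becomes the constant term; compare
\cite[\S1]{Sc}.

Let $a\in\Aut(\C)$ and $V'=V\otimes_{\C,a}\C$. We say that a cuspidal
representation $\tau'$ is \emph{$a$-conjugate} to $\tau$ if
$\delta_P^{1/2}\tau'_v\simeq a(\delta_P^{1/2}\tau_v)$ for almost all $v$. The
same then holds with $\bar P$ in place of $P$, because $\delta_P$ has rational
values at the finite places.

\begin{lemma}\label{lem:conj}
If $\tau'$ is $a$-conjugate to $\tau$, there are $a$-linear bijections of the
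three cohomology spaces which carry the maps $r^+,r^-$ for $(\tau,V)$ to those
for $(\tau',V')$.
\end{lemma}

\begin{proof}
For $R=P^\pm$, the module $H^\bullet(X_R,V)$ is obtained by unnormalized
induction from the $R(\A_\ff)$-module
\[ \varinjlim_{K_R}H^\bullet\bigl(R(F)\backslash
   (G(F_\infty)/K^0\times R(\A_\ff)/K_R),V\bigr). \]
The action by right translations on this module corresponds to the action of
$M(\A_\ff)$ on $\cA(M)$. So $r^\pm$ is pull-back to $X_R$, followed by the map
induced by the projection of this module onto the generalized Hecke eigenspace of
$\delta_R^{1/2}\tau$. The $a$-linear bijection of local systems $V\to V'$
commutes with pull-backs and translations, and hence carries that eigenspace to
the eigenspace of $\delta_R^{1/2}\tau'$.
\end{proof}

\section{Eisenstein series}\label{sec:eis}

Let $\alpha$ be the simple root attached to $P$. In this section $\tau$ is
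isolated and \emph{positive}, meaning that it is the twist of a unitary
representation by $e^{\lambda_0}$, where $\lambda_0\in\fa_M^*$ and
$\langle\lambda_0,\alpha^\vee\rangle>0$. For $f\in\ind_P\cC_\tau$ and
$\lambda\in\fa_{M,\C}^*$, let $f_\lambda\in\ind_P(\cC_\tau\otimes e^\lambda)$ be
the flat section through $f$. Define, by meromorphic continuation,
\[ E(f_\lambda)(g)=\sum_{\gamma\in P(F)\backslash G(F)}f_\lambda(\gamma g),\qquad
   (Tf_\lambda)(g)=\int_{\bar N(\A)}f_\lambda(\bar ng)\,d\bar n. \]
Up to twisting by characters of $G(\A)$, these depend only on
$z=\langle\lambda,\alpha^\vee\rangle$. For an irreducible
$\tau_1\subset\cC_\tau$, let $o(\tau_1)\in\Z$ be the least order at $z=0$ of
$Tf_\lambda$ for $f\in\ind_P\tau_1$. Poles count negatively.

We use two standard facts about the Laurent coefficients at $\lambda=0$. Let $D$
denote the operation of taking such a coefficient.
\begin{itemize}
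\item[(E1)] We have $c^+DE(f_\lambda)=Df_\lambda$ and
$c^-DE(f_\lambda)=DTf_\lambda$. If both vanish, then $DE(f_\lambda)=0$. In
particular $E(f_\lambda)$ and $Tf_\lambda$ have poles of the same order.
\item[(E2)] The forms $DE(f_\lambda)$ span the direct summand $\cE$ of $\cA(G)$
with cuspidal supports $(M,\tau_1)$, $\tau_1\subset\cC_\tau$.
\end{itemize}
The first follows from the formula for the constant terms, since a form without
cuspidal component is determined by its constant terms \cite[II.1.7, I.3]{MW2}.
Further terms occur in that formula only if $\bar P$ is conjugate to $P$. They
are then Weyl translates of these two, so their exponent is negative and the
projection onto $\cA(M)_\tau$ kills them. The second is the case of a maximal
parabolic subgroup in Franke's theorem that automorphic forms are sums of Laurent
coefficients of cuspidal Eisenstein series; see \cite[Corollary 1, p.~236]{Fr}
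and \cite[\S1.3 and Theorem 1.4]{FS}.

\begin{lemma}\label{lem:hol}
If $o(\tau_1)\ge0$ for all $\tau_1\subset\cC_\tau$, then
$\ker r^+\subset\ker r^-$. If $o(\tau_1)>0$ for all $\tau_1\subset\cC_\tau$, then
$r^-=0$.
\end{lemma}

\begin{proof}
As $\tau$ is isolated, $c^+$ and $c^-$ vanish on the summands of $\cA(G)$ with
other cuspidal supports. The Eisenstein series are holomorphic at $0$. Letting
$D$ run through the Taylor coefficients, we get from (E2) a surjection
\[ \bigoplus_D\ind_P\cC_\tau\to\cE,\qquad
   (f^D)_D\mapsto\sum_DDE(f^D_\lambda). \]
Its composite with $c^+$ is $(f^D)_D\mapsto\sum Df^D_\lambda$. This is a
bijection onto $\cA^+$, because the Taylor coefficients of $e^\lambda$ form a
basis of $\C[\fa_M]$. Hence $c^+\colon\cE\to\cA^+$ is an isomorphism, and
$c^-=\Phi\circ c^+$ for a morphism of $(\fg,K)$-modules
$\Phi\colon\cA^+\to\cA^-$. This proves the first assertion.

On $\ind_P\cC_\tau$, the map $\Phi$ is the value of $T$ at $\lambda=0$. If this
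value is zero, then $\Phi$ is zero in cohomology, by the surjectivity in
Lemma~\ref{lem:poly}.
\end{proof}

On $\ind_P\tau$ we have $T=T_\infty\otimes T_\ff$. If $\tau_\infty$ is
essentially tempered, the integral $T_\infty$ converges near $\lambda=0$, and the
image of $T_\infty(0)$ is the Langlands submodule $J$ of
$\ind_{\bar P}\tau_\infty$ \cite[IV.4]{BW}.

\begin{proposition}\label{prop:main}
Let $\tau$ and $\tau'$ be isolated and positive, with $\tau'$ $a$-conjugate to
$\tau$. Suppose that $\tau_\infty$ is essentially tempered and that
$H^\bullet(\ind_{\bar P}\tau_\infty)\ne0$ for some $V$.
\begin{itemize}
\item[(i)] If $o(\tau)<0$, then $o(\tau_1)<0$ for some
$\tau_1\subset\cC_{\tau'}$.
\item[(ii)] If $o(\tau)=0$ and $T_\infty(0)$ is injective, then $o(\tau_1)\le0$
for some $\tau_1\subset\cC_{\tau'}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $k=-o(\tau)\ge0$. Choose $u\in\ind_P\tau_\ff$ such that
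$u^-=z^kT_\ff u_\lambda|_{\lambda=0}$ is not zero. The leading coefficient
\[ \beta\colon\ind_P\tau_\infty\to\cA(G),\qquad
   \beta(f)=z^kE((f\otimes u)_\lambda)\big|_{\lambda=0}, \]
is a morphism of $(\fg,K)$-modules. By (E1), $c^-\beta(f)=T_\infty(0)f\otimes u^-$,
and in case (i) also $c^+\beta=0$. In both cases $\beta$ vanishes on the kernel
of $T_\infty(0)$: by (E1) in case (i), and trivially in case (ii). So $\beta$
factors through a map $J\to\cA(G)$, whose composite with $c^-$ is
\[ J\subset\ind_{\bar P}\tau_\infty\xrightarrow{\ \otimes u^-\ }
   \ind_{\bar P}\tau\subset\ind_{\bar P}(\tau\otimes\C[\fa_M])\subset\cA^-. \]
Let $q$ be the lowest degree of $H^\bullet(\ind_{\bar P}\tau_\infty)$. On $H^q$,
the first map is bijective by Theorem~\ref{thm:RS} and the third by
Lemma~\ref{lem:poly}. The other two are inclusions of direct summands. We thus
obtain $x\in H^q(\cA(G))$ with $r^-x\ne0$, and with $r^+x=0$ in case (i).

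By Lemma~\ref{lem:conj} there is a class with the same properties for
$(\tau',V')$. Now apply Lemma~\ref{lem:hol} to $(\tau',V')$.
\end{proof}

\section{Rankin $L$-functions of regular representations}\label{sec:GL}

We prove Theorem~\ref{thm:A}. Let $G=\GL_{r+t}$, and let $P$ be the block upper
triangular subgroup with $M=\GL_r\times\GL_t$. Choose $c\in\{0,\frac12\}$ such
that $q_{\iota,j}+c\in\frac{r+t-1}2+\Z$, and put
\[ \tau=\pi[c+\tfrac12]\otimes\rho[c],\qquad
   \tau'=\tilde a(\pi)[c+\tfrac12]\otimes\tilde a(\rho)[c]. \]
Both are positive. By the theorem of Jacquet and Shalika
\cite[II, Theorem 4.4]{JS}, the terms of an isobaric sum of cuspidal
representations are determined by almost all its Satake parameters. So $\tau$ and
$\tau'$ are isolated, and $\cC_{\tau'}$ is $\tau'$-isotypic. The two factors of
\[ \delta_P^{1/2}\tau=\pi[c+\tfrac{t+1}2]\otimes\rho[c-\tfrac r2] \]
are algebraic, so $\tau'$ is $a$-conjugate to $\tau$.

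For each $\iota$, the numbers $p_{\iota,i}+c+\frac12$ and $q_{\iota,j}+c$ are
distinct elements of $\frac{r+t-1}2+\Z$. Hence $\ind_{\bar P}\tau_\infty$ has the
infinitesimal character of some $V^\vee$. The sign condition of
Lemma~\ref{lem:nonzero} concerns only the real places $v$. There the weights of
$\pi_v$ are symmetric about $0$, and so are those of $\rho_v$. As
$p_{\iota,i}-q_{\iota,j}\notin\Z$, the degrees $r$ and $t$ are not both odd. The
representation of even degree, being regular, is induced from discrete series of
groups $\GL_2(\R)$, and so is isomorphic to its twist by $\sgn\circ\det$. This
character restricts to the non-trivial character of
$\pi_0(\mathrm S(\Or(r)\times\Or(t)))$. Thus
$H^\bullet(\ind_{\bar P}\tau_\infty)\ne0$. Finally, $T_\infty(0)$ is bijective,
by fact (MW) of the appendix applied to the tempered representations $\pi_v$ and
$\rho_v$ at $s=1/2$.

The function $L(s,\pi\times\rho^\vee)$ is holomorphic at $1/2$
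\cite[Appendice]{MW1}. If it does not vanish there, then $o(\tau)=0$ by
Proposition~\ref{prop:order}. Proposition~\ref{prop:main}(ii) gives
$o(\tau')\le0$, that is, $L(1/2,\tilde a(\pi)\times\tilde a(\rho)^\vee)\ne0$. The
conjugate pair also satisfies the hypotheses, so the converse follows on
replacing $a$ by $a^{-1}$. \qed

\section{Rankin $L$-functions, orthogonal version}\label{sec:SO}

We prove Theorem~\ref{thm:B}. A repeated weight $0$ is singular for a linear
group, but regular for an even orthogonal group. We use the following results of
Arthur \cite[Theorems 1.5.1--1.5.3 and 2.2.1, Proposition 8.3.2]{Ar} on
quasi-split groups $\SO_{2m}$ other than the split $\SO_2$.
\begin{itemize}
\item[(A1)] The Satake parameters and the infinitesimal character of a cuspidal
representation $\sigma$, viewed in $\GL_{2m}$, are those of a self-dual isobaric
sum of cuspidal representations whose self-dual terms are orthogonal. We call
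this sum the \emph{transfer} of $\sigma$.
\item[(A2)] Every orthogonal cuspidal representation $\rho$ of $\GL_{2m}(\A)$ is
a transfer. If $\sigma$ has transfer $\rho$, each $\sigma_v$ lies in the packet
of $\rho_v$. In particular $\sigma_v$ is tempered if $\rho_v$ is.
\end{itemize}
Choose such a group $G_0=\SO_t$ and a cuspidal representation $\sigma$ of
$G_0(\A)$ with transfer $\rho$.

\begin{lemma}\label{lem:sigma}
There is a cuspidal representation $\sigma'$ of $G_0(\A)$, with transfer $\rho'$,
such that $\sigma'_v\simeq a(\sigma_v)$ for almost all $v$. Both $\sigma$ and
$\sigma'$ are isolated. The representation $\rho'$ is orthogonal, with weights
$q_{a^{-1}\iota,j}$.
\end{lemma}

\begin{proof}
A proper Levi subgroup of $G_0$ has a linear factor. By (A1), a system of Hecke
eigenvalues which comes from such a subgroup transfers to an isobaric sum with at
least two terms. By Jacquet--Shalika, a system whose transfer is cuspidal can
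therefore occur only in cusp forms.

The representation $\sigma_\infty$ is tempered, with regular integral
infinitesimal character, so it has cohomology with coefficients in some $V_0$. By
\eqref{eq:franke} for $G_0$, the system of eigenvalues of the $a(\sigma_v)$
occurs in the cohomology of $\cA(G_0)$ with coefficients in $V_0'$. The half-sum
of the positive roots of $G_0$ is integral, so the Satake parameter of
$a(\sigma_v)$ is the image under $a$ of that of $\sigma_v$. This system thus
transfers to $\rho'$. It therefore belongs to a cuspidal representation $\sigma'$
with the infinitesimal character of $(V_0')^\vee$. The last assertion follows
from (A1).
\end{proof}

Let $G=\SO_{2r+t}$ be the quasi-split group with Levi subgroup
$M=\GL_r\times G_0$, and put
\[ \tau=\pi[\tfrac12]\otimes\sigma,\qquad
   \tau'=a(\pi)[\tfrac12]\otimes\sigma'. \]
These are isolated and positive. We have
$\delta_P^{1/2}\tau=\pi[\frac{r+t}2]\otimes\sigma$ with $r+t$ even, so $\tau'$ is
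$a$-conjugate to $\tau$. The hypothesis on the weights says that
$\ind_{\bar P}\tau_\infty$ has the infinitesimal character of some $V^\vee$. At a
real place where $G_0$ has signature $(t_1,t_2)$, the factor of $K^0\cap M$ is
\[ \{(g,h_1,h_2)\in\Or(r)\times\Or(t_1)\times\Or(t_2):
   \det g=\det h_1=\det h_2\}. \]
Its components are distinguished by $\det g$, and $\pi_v$ is isomorphic to its
twist by $\sgn\circ\det$, as in \S\ref{sec:GL}. By Lemma~\ref{lem:nonzero},
Proposition~\ref{prop:main}(i) applies. Every $\tau_1\subset\cC_{\tau'}$ has the
form $a(\pi)[\frac12]\otimes\sigma_1$, where $\sigma_1$ has transfer $\rho'$. So,
by Proposition~\ref{prop:order}, the conclusion reads:
\begin{equation}\label{eq:pole}
\begin{gathered}
\text{if $L(s,\pi\times\rho)\,L(2s,\pi,\wedge^2)$ has a pole at $s=1/2$,}\\
\text{then so does $L(s,a(\pi)\times\rho')\,L(2s,a(\pi),\wedge^2)$.}
\end{gathered}
\end{equation}

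The same argument is valid with $\rho$ omitted, that is, with $t=0$,
$G=\SO_{2r}$ split and $M=\GL_r$. The Rankin factors are then absent, and
\eqref{eq:pole} says that $a(\pi)$ is symplectic. (For other proofs, see
\cite{GR} when $F$ has a real place, and \cite[\S8]{CKT}.) Thus both exterior
square factors have a simple pole, and \eqref{eq:pole} says that
$L(1/2,\pi\times\rho)\ne0$ implies $L(1/2,a(\pi)\times\rho')\ne0$. With
Lemma~\ref{lem:sigma}, we have also shown that $(a(\pi),\rho')$ satisfies the
hypotheses of the theorem. The converse follows on replacing $a$ by $a^{-1}$.
\qed

\begin{remark}\label{rem:exist}
The statement of Theorem~\ref{thm:B} presupposes that $\rho'$ exists. For
completeness we give the argument of \cite[\S8]{CKT}, an induction on $t$, which
works equally well with ordinary cohomology. As in Lemma~\ref{lem:sigma}, the
system of the $a(\sigma_v)$ occurs in the cohomology of $\cA(G_0)$ with
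coefficients in $V_0'$. By (A1), applied to its cuspidal support, it transfers to
an isobaric sum with weights $q_{a^{-1}\iota,j}$. A term which has the weight $0$
twice at some $\iota$ cannot be accompanied by its dual. So it is self-dual,
comes from the orthogonal factor of the Levi subgroup, and is orthogonal of even
degree. The other terms are regular, with integral weights. If there were several
terms, we could apply $a^{-1}$ to the Satake parameters of each, by induction or
by \cite{Cl}. This would express $\rho$ as an isobaric sum with several terms,
contrary to Jacquet--Shalika.
\end{remark}

\appendix
\section{The order of the intertwining operator}

We take $L$-functions without their archimedean factors. These factors are finite
and non-zero at the points considered, so the choice is immaterial. We use the
following result of M{\oe}glin and Waldspurger \cite[\S\S I.6, I.10]{MW1}.
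\begin{itemize}
\item[(MW)] Let $\delta,\delta'$ be irreducible tempered representations of
general linear groups over a local field. The standard operator
$\delta[s]\times\delta'\to\delta'\times\delta[s]$, divided by
$L(s,\delta\times\delta'^\vee)$, is holomorphic and bijective for
$|\operatorname{Re}s|<1$.
\end{itemize}
Indeed, the normalized operator is holomorphic for $\operatorname{Re}s>-1$, and
its inverse is the normalized operator in the other direction at $-s$. Here and
below we use that local $L$-factors have no zeros, and that those of tempered
representations have no poles for $\operatorname{Re}s>0$.

\begin{proposition}\label{prop:order}
Let $\pi$ and $\rho$ be unitary cuspidal representations, tempered at infinity.
For $G=\GL_{r+t}$,
\[ o(\pi[c+\tfrac12]\otimes\rho[c])=\ord_{s=1/2}L(s,\pi\times\rho^\vee). \]
For $G=\SO_{2r+t}$ and any cuspidal $\sigma$ with transfer $\rho$,
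\[ o(\pi[\tfrac12]\otimes\sigma)
   =\ord_{s=1/2}L(s,\pi\times\rho^\vee)\,L(2s,\pi,\wedge^2), \]
where the Rankin factor is omitted if $t=0$.
\end{proposition}

The factorization in the proof is that of Ta\"ibi and Waldspurger in the appendix
to \cite{CKT}; see also \cite[Appendix B]{JZ}.

\begin{proof}
We may take $c=0$. Put $\sigma=\rho$ in the linear case, and let
$T(s)=\bigotimes T_v(s)$ be the operator on $\ind_P(\pi[s]\otimes\sigma)$. On
vectors which are spherical outside a large finite set $S$, the
Gindikin--Karpelevich formula \cite[Proposition 4.3.1]{Sh} expresses $T(s)$ as
$\bigotimes_{v\in S}T_v(s)$ times
\[ \frac{L^S(s,\pi\times\rho^\vee)}{L^S(s+1,\pi\times\rho^\vee)}\cdot
   \frac{L^S(2s,\pi,\wedge^2)}{L^S(2s+1,\pi,\wedge^2)}, \]
the second fraction being absent in the linear case. At $s=1/2$ the denominators
are absolutely convergent Euler products \cite{JS}, and the archimedean $T_v(s)$
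are holomorphic and non-zero.

Let $v$ be finite. Being unitary and generic, $\pi_v$ is a product of
representations $\delta_i[x_i]$, with $\delta_i$ in the discrete series and
$-\frac12<x_i<\frac12$ \cite{Ta}. The same holds for $\rho_v$. In particular
$L(1,\pi_v,\wedge^2)$ is finite. It remains to show that
$T_v(s)/L(s,\pi_v\times\rho_v^\vee)$ is holomorphic and non-zero at $s=1/2$.

Let $\xi$ be the product of those factors $\delta'_j[y_j]$ of $\rho_v$ for which
$y_j>0$. Then $\sigma_v$ is fully induced from some $\xi\otimes\sigma_0$. In the
linear case $\sigma_0$ is the product of the other factors. In the orthogonal
case $\sigma_0$ is tempered: the packet of $\rho_v$ is made up of such induced
representations, and they are irreducible by \cite[Th\'eor\`eme 2.11]{MW3}. By
the product formula for intertwining operators, $T_v(s)=T_2(s)T_1(s)$, where
$T_1$ moves $\pi_v[s]$ past $\xi$, and $T_2$ is the integral over the remaining
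roots of $\bar N$.

At $s=1/2$ the exponents along the roots crossed by $T_1$ are
$\frac12+x_i-y_j\in(-\frac12,1)$. By (MW), $T_1(s)/L(s,\pi_v\times\xi^\vee)$ is
holomorphic and bijective there. The exponents along the remaining roots are
\[ \tfrac12+x_i-y\ \ (y\le0)\quad\text{in the linear case,}\qquad
   \tfrac12+x_i,\ \ \tfrac12+x_i+y_j,\ \ 1+x_i+x_k
   \quad\text{in the orthogonal case.} \]
They are all positive. So $T_2(s)$ converges near $1/2$ and is non-zero there
\cite[\S IV.1 and Proposition IV.2.1]{Wa}. For the same reason
$L(s,\pi_v\times\rho_v^\vee)/L(s,\pi_v\times\xi^\vee)$ is finite and non-zero at
$1/2$.
\end{proof}

\end{document}
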